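# Convex cocompactness of purely pseudo-Anosov subgroups of bounded rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farb and Mosher asked whether a finitely generated free subgroup of a mapping class group is convex cocompact as soon as its nontrivial elements are pseudo-Anosov. We prove that, for a given surface, all but finitely many conjugacy classes of two-generator purely pseudo-Anosov subgroups are free and convex cocompact. This carries Delzant's finiteness theorem from hyperbolic groups to mapping class groups. In higher rank, we prove that the minimal exceptions form finitely many conjugacy classes. It follows that, in each rank, the question has a positive answer in a finite index subgroup.

We also show that every faithful purely pseudo-Anosov representation of $F_2$ satisfies the strong $Q$-conditions in the curve graph.

## 1. Introduction

Let $S$ be a connected orientable surface of genus $g$ with $p$ punctures, where $3g-3+p\geq 2$. Let $\mathrm{Mod}(S)$ be its mapping class group and $\mathcal C(S)$ its curve graph. The *rank* of a group is its minimal number of generators. Our goal is to compare two conditions on subgroups of $\mathrm{Mod}(S)$ of a given rank.

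### 1.1. Convex cocompactness

The first condition is due to Farb and Mosher [FM02]. We use the equivalent form found by Kent–Leininger [KL08] and Hamenstädt [Ham05].

**Definition 1.1.** A finitely generated subgroup of $\mathrm{Mod}(S)$ is *convex cocompact* if its orbit maps to $\mathcal C(S)$ are quasi-isometric embeddings. It is *Schottky* if it is moreover free.

### 1.2. Purely pseudo-Anosov subgroups

A subgroup is *purely pseudo-Anosov* if all its nontrivial elements are pseudo-Anosov. Schottky groups have this property, and Farb and Mosher asked about the converse.

**Question 1.2** ([FM02]). Is every finitely generated, free, purely pseudo-Anosov subgroup convex cocompact?

The same question is asked without the freeness assumption. For closed surfaces, it is a case of Gromov's question on the hyperbolicity of groups without Baumslag–Solitar subgroups.

### 1.3. Known results

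The answer is positive inside several particular subgroups, such as point-pushing groups [KLS09], hyperbolic fibered $3$-manifold groups [DKL14] and suitably embedded right-angled Artin groups [KMT17]. It is positive for undistorted subgroups [BBKL20]. Fujiwara [Fuj15] proved that uniformly large powers of two independent pseudo-Anosov elements generate a Schottky group.

Bowditch [Bow09] and Dahmani–Fujiwara [DF09] proved that a *fixed* one-ended finitely presented group has finitely many purely pseudo-Anosov copies up to conjugacy. Their theorems give no information when the abstract group varies or is free.

For hyperbolic groups, a bound on the rank suffices. Delzant [Del91] proved a statement of Gromov: a torsion-free hyperbolic group has finitely many conjugacy classes of non-free two-generator subgroups. Kapovich and Weidmann [KW03, KW04] treated higher rank. In particular, a group of rank $k$ acting on a hyperbolic space is free and quasi-isometrically embedded if its minimal displacement is large in terms of $k$.

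The hypothesis of this last result cannot be achieved in $\mathcal C(S)$ by passing to a finite index subgroup. If $\alpha$ and $\beta$ fill $S$, then all the pseudo-Anosov elements $T_\alpha^NT_\beta^{-N}$ move $\alpha$ by at most $2d(\alpha,\beta)$.

### 1.4. Results

This leaves two problems, both open as far as we know.

**Question 1.3.** Does Delzant's finiteness theorem hold for purely pseudo-Anosov subgroups of $\mathrm{Mod}(S)$? Given $k$, does Question 1.2 have a positive answer for the subgroups of rank at most $k$ of some finite index subgroup?

We answer both positively.

**Theorem 1.4.** *All but finitely many conjugacy classes of two-generator purely pseudo-Anosov subgroups of $\mathrm{Mod}(S)$ are Schottky.*

This is the case $k=2$ of our main theorem.

**Definition 1.5.** A purely pseudo-Anosov subgroup $H$ of rank $k\geq2$ is *exceptional* if

1. every subgroup of $H$ of rank less than $k$ is convex cocompact;
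2. $H$ is freely indecomposable, or is not convex cocompact.

**Theorem 1.6.** *For every $k\geq2$, there are finitely many conjugacy classes of exceptional subgroups of rank $k$ in $\mathrm{Mod}(S)$.*

**Corollary 1.7.** *Let $k\geq 2$, and let $H$ range over the purely pseudo-Anosov subgroups of rank at most $k$.*

1. *There is a finite set $\mathcal E_k$ of nontrivial purely pseudo-Anosov subgroups such that $H$ is Schottky if and only if it contains no conjugate of a member of $\mathcal E_k$.*
2. *There is $\Lambda=\Lambda(S,k)$ such that $H$ is Schottky whenever all its nontrivial elements have dilatation larger than $\Lambda$.*
3. *There is a finite index subgroup $\Gamma_k<\mathrm{Mod}(S)$ such that every $H<\Gamma_k$ is Schottky.*

*Moreover, for fixed $S$ and $k$, there is an algorithm deciding whether $k$ given mapping classes generate a Schottky group.*

**Remark 1.8.** We do not settle Question 1.2 itself. Theorem 1.6 reduces it, in each rank, to finitely many groups, but the proof does not list them. For the same reason, $\Lambda$, $\Gamma_k$ and the algorithm are not explicit. Exceptional subgroups do exist, since Kent and Leininger [KL24] constructed purely pseudo-Anosov closed surface groups.

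**Remark 1.9.** If $S$ is closed, the extension of a Schottky group by $\pi_1(S)$ is hyperbolic [FM02]. Hence, in each genus, all but finitely many isomorphism classes of surface-by-$F_2$ groups with faithful purely pseudo-Anosov monodromy are hyperbolic.

On primitive elements, we obtain a statement without exceptions. In the language of [Flé25], its conclusion is the strong $Q$-conditions.

**Theorem 1.10.** *Let $\rho:F_2\to\mathrm{Mod}(S)$ be injective with purely pseudo-Anosov image. For every $\lambda$, only finitely many conjugacy classes of primitive elements $w$ are such that $\rho(w)$ moves some curve by at most $\lambda$.*

Our descent is analogous to the alternative used by Fléchelles [Flé25], following Lee and Xu [LX20], to study $F_2$ acting on $\mathbb H^d$. For a basis made of long elements, either the translates of a hyperplane are ordered, which produces quasi-geodesics, or two axes run against each other and a change of basis subtracts lengths. Fléchelles shows that large scale geometry is enough to run this argument. We work in $\mathcal C(S)$ and in any rank, using the minimal carrier graphs of White [Whi02] in place of bases.

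The obstacle is that $\mathcal C(S)$ is locally infinite, so the descent can stop at infinitely many different short generating sets. We handle these by using walls coming from very large subsurface projections, and Behrstock's inequality orders them. Splitting a group along large projections is also the strategy of [Bow09, DF09], and ultralimits of homomorphisms to $\mathrm{Mod}(S)$ are used in [BDS11].

Section 2 collects the results we quote. Section 3 introduces limit groups, and Section 4 studies them. Section 5 carries out the descent and proves Theorem 1.6 and its consequences. Theorem 1.10 is proved in Section 6, and Section 7 lists some questions.

## 2. Curves, projections and walls

### 2.1. Reminders on hyperbolicity

By [MM99], $\mathcal C(S)$ is hyperbolic and pseudo-Anosov elements generate convex cocompact cyclic groups. Write $(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$, and fix an integer $\delta$ such that
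$$(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta$$
for all curves $w,x,y,z$. We often use the identity $(x|z)_y+(y|z)_x=d(x,y)$. If $q$ lies on a geodesic from $x$ to $y$ and $d(x,q)\leq(y|z)_x$, then $(q|z)_x\geq d(x,q)-\delta$, so that
$$d(q,z)\leq d(x,z)-d(x,q)+2\delta.\tag{2.1}$$

### 2.2. Subsurface projections

Two curves are *disjoint* if their intersection number is zero. A *domain* is an isotopy class of connected essential subsurfaces other than pairs of pants. Its *complexity* is $0$ for an annulus, and is otherwise the number of curves in a pants decomposition. For a proper domain $Y$, we let $\partial Y$ be its set of essential boundary curves.

Markings are complete clean markings in the sense of [MM00], and they form finitely many $\mathrm{Mod}(S)$-orbits. We let $d_Y(\mu,\nu)$ be the diameter of the union of the projections of $\mu$ and $\nu$ to the curve graph of $Y$. It satisfies the triangle inequality, and for fixed $\mu,\nu$ it is bounded independently of $Y$.

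**Fact 2.1.** *There is $E=E(S)$ such that the following hold for all markings $\mu,\nu$.*

1. ([MM00, Thm. 3.1]) *If $Y$ is proper and $d_Y(\mu,\nu)>E$, then every geodesic of $\mathcal C(S)$ from a base curve of $\mu$ to a base curve of $\nu$ has a vertex disjoint from $\partial Y$.*
2. ([MM00, Thm. 6.12]) *For each $K$, finitely many $\phi\in\mathrm{Mod}(S)$ satisfy $d_Y(\mu,\phi\mu)\leq K$ for all $Y$.*
3. ([MM00], [BHS19, Lm. 2.5]) *For each $K$ there is $N=N(K,S)$ with the following property. If $d_W(\mu,\nu)\leq K$ for all $W$ of complexity larger than $j$, then at most $N$ domains $Y$ of complexity $j$ satisfy $d_Y(\mu,\nu)>E$.*
4. ([Beh06]) *If $\partial Y$ and $\partial Z$ intersect, then $\min\{d_Y(\mu,\partial Z),d_Z(\mu,\partial Y)\}\leq E$.*
5. ([BM11]) *Any three markings $\mu_1,\mu_2,\mu_3$ have a* median*, that is, a marking $m$ with $d_Y(m,\mu_i)\leq d_Y(\mu_i,\mu_l)+E$ for all $Y$ and all $i\neq l$.*

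**Fact 2.2** ([BBF15, Prop. 5.8]). *The domains can be colored with finitely many colors so that distinct domains of the same color have intersecting boundaries, and so that a finite index subgroup $\Gamma<\mathrm{Mod}(S)$ preserves each color.*

We refine the coloring so that domains of the same color have the same complexity.

For a nonempty finite set $\mathcal A$ of curves, let $\mathcal A^\perp$ be the set of curves disjoint from all members of $\mathcal A$. It depends only on the subsurface filled by $\mathcal A$, and strictly increasing chains of essential subsurfaces have bounded length.

We may thus let $\kappa(\mathcal A)$ be the largest number of distinct nonempty sets in a sequence $\mathcal A^\perp\supset\mathcal A_1^\perp\supset\cdots$ with $\mathcal A\subset\mathcal A_1\subset\cdots$. The function $\kappa$ is bounded and $\mathrm{Mod}(S)$-invariant, and it vanishes exactly when $\mathcal A^\perp$ is empty. If $\mathcal A\subset\mathcal A'$, then $\kappa(\mathcal A)\geq\kappa(\mathcal A')$, with equality only if $\mathcal A^\perp=\mathcal A'^\perp$.

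### 2.3. Walls

A *wall* in a set $V$ is a partition of $V$ into two nonempty *sides*. Two walls are *nested* if a side of one is disjoint from a side of the other.

**Fact 2.3** (Dunwoody, see [DD89, II.1 and Thm. II.2.20]). *Let a group $G$ act on $V$.*

1. *Let $\mathcal W$ be an invariant set of pairwise nested walls such that any two points are separated by finitely many of them. Then there are a $G$-tree with edge set $\mathcal W$ and an equivariant map $x$ from $V$ to its vertices, such that a wall separates $u$ from $v$ if and only if the corresponding edge separates $x(u)$ from $x(v)$.*
2. *Suppose that $V$ is the vertex set of a connected $G$-graph, and that some wall is crossed by finitely many edges. Then some wall crossed by finitely many edges is nested with all its translates.*

If a finitely generated group acts on a tree with trivial edge stabilizers, its vertex stabilizers are free factors. By Grushko's theorem they are finitely generated, and a proper free factor has smaller rank.

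## 3. Limit groups

### 3.1. Definition

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$, to which "almost every $n$" refers. A *limit* curve, marking, domain or mapping class is a sequence of such objects, up to equality for almost every $n$. Distances and the quantities $d_Y$ extend to limit objects by taking $\omega$-limits in $\mathbb N\cup\{\infty\}$. Colors, complexity, disjointness and $\kappa$ extend in the same way.

**Definition 3.1.** Let $F$ be a finitely generated free group, and let $\rho_n:F\to\mathrm{Mod}(S)$ be homomorphisms with purely pseudo-Anosov images. Suppose that some limit curve $o=(o_n)$ satisfies $\lim_\omega d(o_n,\rho_n(g)o_n)<\infty$ for all $g\in F$. The associated *limit group* $L$ is the image of $F$ in the group of limit mapping classes.

A nontrivial element $a=(a_n)$ of $L$ is pseudo-Anosov for almost every $n$. Hence $L$ is torsion-free and *acts freely on the proper limit domains*. It also acts on the graph $\mathcal C$ of limit curves at finite distance from $o$, which is connected and $\delta$-hyperbolic. We denote by $|a|$ the word length in $L$.

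**Definition 3.2.** A subgroup $A<L$ is *displacing* if there is $C$ such that $|a|\leq C\,d(o,ao)+C$ for all $a\in A$.

This does not depend on the choice of $o$ in $\mathcal C$. It passes to subgroups and to finite index overgroups.

**Proposition 3.3.** *If $L$ is displacing, then there is $K$ such that, for almost every $n$, the map $\rho_n$ factors through $L$ and $a\mapsto\rho_n(a)o_n$ is a $(K,K)$-quasi-isometric embedding of $L$.*

*Proof.* The group $L$ embeds quasi-isometrically in $\mathcal C$, so it is hyperbolic and hence finitely presented. Its finitely many relations hold for almost every $n$.

Given $r$, the inequalities expressing this quasi-isometric embedding hold on the ball of radius $r$ of $L$ for almost every $n$. For such $n$, geodesics of $L$ are sent to $r$-local quasi-geodesics with constants independent of $r$ and $n$. If $r$ is large, these are global quasi-geodesics with uniform constants [CDP90, Ch. 3]. ∎

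### 3.2. Bounded subgroups

A limit marking is *admissible* if its base curves lie in $\mathcal C$.

**Definition 3.4.** Let $A<L$ be finitely generated and let $\nu$ be admissible. For a limit domain $Y$, the *$Y$-classes* are the equivalence classes in $A$ of the relation $d_Y(a\nu,a'\nu)<\infty$. We call $Y$ *active* for $(A,\nu)$ if there are at least two $Y$-classes. We say that $A$ is *bounded at $\nu$* if no limit domain is active, and *bounded* if this holds for some admissible $\nu$.

The domain $S$ is never active.

**Lemma 3.5.** *If $A$ is bounded, there are an injective homomorphism $j:A\to\mathrm{Mod}(S)$ and mapping classes $\phi_n$ such that each $a\in A$ satisfies $\phi_na_n\phi_n^{-1}=j(a)$ for almost every $n$. If $j(A)$ is convex cocompact, then $A$ is displacing.*

*Proof.* Let $A$ be bounded at $\nu$. Choose $\phi_n$ so that $\phi_n\nu_n$ is a fixed marking for almost every $n$. Given $a$, choose $Y_n$ maximizing $d_{Y_n}(\nu_n,a_n\nu_n)$. The limit domain $(Y_n)$ is not active, so these maxima have a finite limit. By Fact 2.1(2), $\phi_na_n\phi_n^{-1}$ is almost everywhere equal to a fixed element $j(a)$. The map $j$ is an injective homomorphism.

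The last assertion holds because word length in $L$ is at most a constant times word length in $A$. ∎

## 4. The structure of limit groups

The exact statement we need is the following.

**Theorem 4.1.** *Let $L$ be a limit group.*

1. *If every bounded free factor of $L$ is displacing, then $L$ is displacing.*
2. *If $L$ is freely indecomposable and not cyclic, then $L$ is bounded.*

Here $L$ counts as a free factor of itself.

### 4.1. Preliminary results

**Lemma 4.2.** *Suppose that $A$ is not bounded at $\nu$, and let $\mathcal Y$ be the set of active domains of maximal complexity. Then*

1. *the endpoints of an edge of the Cayley graph of $A$ lie in distinct $Y$-classes for only finitely many $Y\in\mathcal Y$;*
2. *$\mathcal Y$ is a finite union of $A$-orbits;*
3. *for each $Y\in\mathcal Y$, finitely many edges join distinct $Y$-classes, so there are finitely many $Y$-classes.*

*Proof.* Let $j$ be the maximal complexity and let $s$ be a generator of $A$. Choosing maximizers as in Lemma 3.5, we find $K$ such that, for almost every $n$, all $W$ of complexity larger than $j$ satisfy $d_W(\nu_n,s_n\nu_n)\leq K$. By Fact 2.1(3), the set $\mathcal Y_s$ of those $Y\in\mathcal Y$ with $d_Y(\nu,s\nu)=\infty$ is finite.

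The edge $(a,as)$ joins distinct $Y$-classes if and only if $a^{-1}Y\in\mathcal Y_s$. This gives (1) and (2). It also gives (3), because $a\mapsto a^{-1}Y$ is injective. ∎

**Lemma 4.3.** *Every bounded subgroup $A<L$ is contained in a bounded free factor of $L$.*

*Proof.* Let $A$ be bounded at $\nu$, and let $B$ be a free factor of $L$ of minimal rank containing $A$. Suppose that $B$ is not bounded at $\nu$, and let $Y$ be active for $(B,\nu)$ of maximal complexity. Each $Y$-class is a union of cosets $bA$, since $d_Y(b\nu,ba\nu)=d_{b^{-1}Y}(\nu,a\nu)$ is finite.

Form a connected graph from the Cayley graph of $B$ by identifying the vertices in each coset $bA$ and keeping all the edges. The group $B$ acts freely on these edges. By Lemma 4.2, a $Y$-class defines a wall crossed by finitely many of them. Fact 2.3(2) provides such a wall which is nested with its translates.

The stabilizer of this wall is finite, hence trivial. Each edge crosses finitely many of its translates, so Fact 2.3(1) applies. We get a $B$-tree with trivial edge stabilizers in which $x(A)$ is fixed by $A$ but not by $B$. The stabilizer of $x(A)$ is a proper free factor of $B$ containing $A$, which contradicts minimality. ∎

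The next lemma says that a long path in $L$ carries curves which fill $S$. It is in the spirit of [BBKL20] and [KMT17]. The induction on $D$ is the usual proof of Brown's lemma in Ramsey theory.

Let $A<L$ act freely on a set $\mathcal P$ with finitely many orbits. Let $h:\mathcal P\to A$ be equivariant, and let $\alpha$ be an equivariant map from $\mathcal P$ to limit curves. An *$R$-chain* is a sequence of distinct elements $e_1,\dots,e_m$ of $\mathcal P$ with $|h(e_i)^{-1}h(e_{i+1})|\leq R$ for all $i$. It is *$D$-thin* if there are $D$ limit curves such that each $\alpha(e_i)$ is disjoint from one of them.

**Lemma 4.4.** *For all $R$ and $D$, there is a bound $N(R,D)$ on the length of $D$-thin $R$-chains.*

*Proof.* Suppose first that $D=1$. Define $\kappa$ on a chain as its value on the curves of the chain, so that it is positive exactly on $1$-thin chains. Let $\kappa_m$ be the maximum of $\kappa$ over $R$-chains of length $m$. This sequence is non-increasing. If there is no bound, it equals a constant $\kappa_\infty>0$ from some index $m_0$ on.

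Take a very long $R$-chain with $\kappa=\kappa_\infty$. Every block of $m_0$ consecutive terms also has $\kappa=\kappa_\infty$. So, for almost every $n$, all these blocks have the same nonempty set $\mathcal A_n^\perp$ of disjoint curves as the whole chain.

There are finitely many $A$-orbits of $R$-chains of length $m_0$. Hence some $a\neq1$ sends one block to another, and $a_n$ preserves $\mathcal A_n^\perp$ for almost every $n$. This set has diameter at most $2$, which is impossible since $a_n$ is pseudo-Anosov.

Now let $D>1$, and call $e_i$ red if $\alpha(e_i)$ is disjoint from the first of the $D$ curves. A run of consecutive terms which are not red has length at most $N'=N(R,D-1)$. So the red terms form a $1$-thin $R(N'+1)$-chain, and there are at most $N''=N(R(N'+1),1)$ of them. The length of the chain is at most $N''+(N''+1)N'$. ∎

### 4.2. Ordering of walls

Let $L_0$ be the finite index subgroup of $L$ made of the elements that lie in $\Gamma$ for almost every $n$. It preserves the color of every limit domain. A color is *active* if some domain of that color is.

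**Proposition 4.5.** *Let $A<L_0$ be finitely generated and not bounded at $\nu$. Then $A$ acts on a tree $\mathcal T$ with trivial edge stabilizers and finitely many orbits of edges. There are an equivariant map $x$ from $A$ to the vertices of $\mathcal T$, and an equivariant choice of a proper limit domain $Y(e)$ for each edge $e$, such that*

1. *each edge $e$ separates $x(A)$, and if it separates $x(a)$ from $x(a')$, then $d_{Y(e)}(a\nu,a'\nu)=\infty$;*
2. *for each vertex $v$, there is an admissible $\nu'$ such that $(A_v,\nu')$ has fewer active colors than $(A,\nu)$, where $A_v$ is the stabilizer of $v$.*

*Proof.* Pick an active domain of maximal complexity, and let $\mathcal Z$ be the set of active domains of its color. Let $\mathcal W$ be the set of walls $\{X,A\setminus X\}$, where $X$ is a $Y$-class for some $Y\in\mathcal Z$. By Lemma 4.2, $\mathcal W$ has finitely many $A$-orbits, and two elements of $A$ are separated by finitely many walls. Each wall is crossed by finitely many edges of the Cayley graph, so its stabilizer is finite, hence trivial.

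Two walls coming from the same domain are clearly nested. For distinct $Y,Z\in\mathcal Z$, set
$$U_Y=\{a\in A: d_Y(a\nu,\partial Z)=\infty\},\qquad U_Z=\{a\in A:d_Z(a\nu,\partial Y)=\infty\}.$$
These sets are disjoint by Facts 2.2 and 2.1(4). The complement of $U_Y$ is empty or is a single $Y$-class, so every wall coming from $Y$ has a side inside $U_Y$. The same holds for $Z$. Therefore all the walls are pairwise nested.

Fact 2.3(1) now gives $\mathcal T$ and $x$. We choose for $Y(e)$ a domain from which the wall $e$ comes, and (1) holds.

For (2), we may assume that $A_v$ is infinite. Let $J$ be the segment from $v$ to $x(1)$. Let $\Sigma$ be the finite set of elements of $A$ sending some edge of $J$ to an edge of $J$. If an edge $e$ separates $v$ from both $x(a)$ and $x(a')$, where $a,a'\in A_v$, then $a^{-1}e$ and $a'^{-1}e$ lie in $J$. Hence $a^{-1}a'\in\Sigma$.

Choose $a_1,a_2,a_3\in A_v$ with $a_i^{-1}a_l\notin\Sigma$ for $i\neq l$. Let $\nu'$ be a median of $a_1\nu,a_2\nu,a_3\nu$. It is admissible by Fact 2.1(5) applied to $S$.

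Let $Y\in\mathcal Z$. Some $Y$-class $X$ has infinite intersection with $A_v$. By the above, only finitely many elements of $A_v$ are separated from $v$ by a given wall, so $v$ lies on the side $X$ of $\{X,A\setminus X\}$. Consequently, for each $a\in A_v$, at least two of $aa_1,aa_2,aa_3$ lie in $X$. By Fact 2.1(5), $d_Y(a\nu',b\nu)$ is finite for all $b\in X$. As $X$ does not depend on $a$, the domain $Y$ is not active for $(A_v,\nu')$.

The same argument, with $X=A$, shows that a domain which is not active for $(A,\nu)$ is not active for $(A_v,\nu')$. So we have removed one active color and created none. ∎

### 4.3. Linear progress

**Proposition 4.6.** *In Proposition 4.5, if all vertex stabilizers are displacing, then so is $A$.*

*Proof.* We may take for $o$ a base curve of $\nu$. We write $d(a,a')$ for $d(ao,a'o)$, and similarly for Gromov products. To each edge $e$ of $\mathcal T$ we assign equivariantly an element $h(e)\in A$, a curve $\alpha(e)$ of $\partial Y(e)$, and two elements $p^\pm(e)\in A$ whose images under $x$ lie on the two sides of $e$.

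By Fact 2.1(1), if $e$ separates $x(a)$ from $x(a')$, then every geodesic from $ao$ to $a'o$ has a vertex disjoint from $\alpha(e)$. In particular $\alpha(e)\in\mathcal C$. There are finitely many orbits of edges, so there is an integer $C\geq1$ with
$$d(h(e)o,\alpha(e))\leq C-1,\qquad d(h(e),p^\pm(e))\leq C\qquad\text{for all } e.$$

Let $a\in A$, and let $e_1,\dots,e_m$ be the edges of the segment from $x(1)$ to $x(a)$. Set $h_i=h(e_i)$, $h_0=1$ and $h_{m+1}=a$. The constants below do not depend on $a$.

*Consecutive terms.* Up to translation, the edges at a vertex $v$ form finitely many configurations, each with finitely many $A_v$-orbits. Hence $h_i^{-1}h_{i+1}$ lies in one of finitely many sets of the form $sA_vs'$. The groups $A_v$ are displacing, so there is $C_1$ with
$$|h_i^{-1}h_{i+1}|\leq C_1\,d(h_i,h_{i+1})+C_1\qquad(0\leq i\leq m).\tag{4.1}$$

*Alignment.* Let $0\leq i<l\leq m+1$. Let $p$ be the element $p^\pm(e_i)$ on the side of $x(1)$, or $p=1$ if $i=0$. Let $q$ be the element $p^\pm(e_l)$ on the side of $x(a)$, or $q=a$ if $l=m+1$. Fix a geodesic $\gamma$ from $po$ to $qo$. Its length is at most $d(h_i,h_l)+2C$.

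For $i<j<l$, the edge $e_j$ separates $x(p)$ from $x(q)$, so $\alpha(e_j)$ is disjoint from a vertex of $\gamma$. Thus $(p|q)_{h_j}\leq C$, whence $(h_i|h_l)_{h_j}\leq 3C$. In other words
$$d(h_i,h_l)\geq d(h_i,h_j)+d(h_j,h_l)-6C.\tag{4.2}$$

*Progress.* Suppose that $d(h_i,h_l)\leq7C$. Applying (4.2) twice gives $d(h_j,h_{j+1})\leq19C$ for $i\leq j<l$. By (4.1), the edges $e_{i+1},\dots,e_{l-1}$ form an $R$-chain with $R=C_1(19C+1)$. This chain is $(9C+1)$-thin, because $\gamma$ has at most $9C+1$ vertices. By Lemma 4.4, there is therefore $M$ such that $d(h_i,h_l)>7C$ whenever $l-i\geq M$.

Set $t_i=d(1,h_i)$. By (4.2), we have $t_{i+M}\geq t_i+C$ and $d(1,a)\geq t_i-6C$. Hence $m$ is bounded by an affine function of $d(1,a)$. Inequality (4.2) also gives
$$\sum_{i=0}^m d(h_i,h_{i+1})\leq d(1,a)+6C(m+1).$$
Summing (4.1), we conclude that $|a|$ is bounded by an affine function of $d(1,a)$. ∎

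*Proof of Theorem 4.1.* For (1), we show that every finitely generated $A<L_0$ is displacing. We argue by induction on the number of active colors of $(A,\nu)$, over all admissible $\nu$. If there is none, Lemma 4.3 puts $A$ in a bounded free factor of $L$, which is displacing by assumption. Otherwise, Propositions 4.5 and 4.6 give the inductive step, since vertex stabilizers are finitely generated. Thus $L_0$ is displacing, and so is $L$.

For (2), $L$ is torsion-free, so it is one-ended by Stallings' theorem. Hence $L_0$ is one-ended, and it fixes a vertex in any tree given by Proposition 4.5. Applying part (2) of that proposition repeatedly, we find that $L_0$ is bounded. By Lemma 4.3, $L$ has a nontrivial bounded free factor, which can only be $L$. ∎

## 5. The descent

In this section, $F$ is free of rank $k\geq2$.

### 5.1. Carriers

**Definition 5.1.** A *carrier* for $\rho:F\to\mathrm{Mod}(S)$ is a tree $T$ with a free cocompact action of $F$, together with a $\rho$-equivariant map $f$ from its vertices to those of $\mathcal C(S)$. The *length* of an edge $(x,z)$ is $d(f(x),f(z))$. The length of the carrier is the sum of these lengths over the edges of $T/F$.

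Removing vertices of valence one and erasing vertices of valence two does not increase length. So there is a carrier of minimal length in which all valences are at least three. For such carriers there are finitely many possible graphs $T/F$.

Now let $\rho_n:F\to\mathrm{Mod}(S)$ have purely pseudo-Anosov images, and let $(T,f_n)$ be carriers for them with the same $F$-tree $T$. An edge is *short* if its length has a finite $\omega$-limit, and *long* otherwise. A *cluster* is a component of the forest formed by all the vertices and the short edges.

The stabilizer $F_Q$ of a cluster $Q$ is a free factor of $F$. The restrictions of the $\rho_n$ to $F_Q$ satisfy Definition 3.1, with $o_n=f_n(v)$ for a vertex $v$ of $Q$. Let $L_Q$ be their limit group.

If $Q_1,\dots,Q_r$ represent the orbits of clusters, then $F=F_{Q_1}*\cdots*F_{Q_r}*F'$ for suitable representatives and a free group $F'$. We set
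$$\overline F=L_{Q_1}*\cdots*L_{Q_r}*F'.$$
Let $\overline T$ be the quotient of $T$ by the kernel of $F\to\overline F$. It is a connected graph on which $\overline F$ acts freely and cocompactly. Collapsing its clusters gives a Bass–Serre tree, so each long edge separates $\overline T$.

We use two equivariant moves on carriers. *Attaching a hair* adds an edge from a vertex to a new vertex, which we count in the same cluster. *Sliding* replaces a long edge $(x,z)$ by $(y,z)$, where $y$ is in the cluster of $x$. Both moves produce trees. The sequence $(T,f_n)$ is *taut* if, for almost every $n$, no succession of these moves decreases the length. Carriers of minimal length are taut.

**Proposition 5.2.** *Suppose that $(T,f_n)$ is taut and that every $L_Q$ is displacing. Then, for almost every $n$, the group $\rho_n(F)$ is convex cocompact and isomorphic to $\overline F$.*

We keep these assumptions until the end of the proof. By Proposition 3.3, for almost every $n$, the maps $\rho_n$ and $f_n$ descend to $\overline F$ and $\overline T$, and $f_n$ embeds each cluster of $\overline T$ quasi-isometrically with uniform constants. By the Morse lemma, there is an integer $D_0$ such that every geodesic between two points of the image of a cluster stays within $D_0$ of that image.

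We identify vertices with their images under $f_n$, and write $|uv|$ for $d(f_n(u),f_n(v))$.

### 5.2. Long edges do not cancel

The next lemma resembles the subtractive half of the alternative: a long cancellation would shorten the carrier.

**Lemma 5.3.** *There is $b$ such that the following holds for almost every $n$. Let $(x,z)$ be an oriented long edge of $\overline T$, and let $Q$ be the cluster of $x$. Then*

1. *$(y|z)_x\leq b$ for every vertex $y$ of $Q$;*
2. *$(z|z')_x\leq b$ for every other oriented long edge $(x',z')$ with $x'\in Q$.*

*Proof.* Set $a=D_0+2\delta+1$. Suppose that $(y|z)_x>a$, and let $q$ be the point at distance $a$ from $x$ on a geodesic from $x$ to $y$. Some vertex $y'$ of $Q$ is within $D_0$ of $q$. By (2.1), $|y'z|\leq|xz|-1$, so sliding the edge to $y'$ contradicts tautness. This proves (1), with constant $a$.

For (2), set $D=2a+\delta$. If $|xx'|>D$, then (1) gives $(z'|x')_x=|xx'|-(z'|x)_{x'}>a+\delta$. Since $(z|x')_x\leq a$, hyperbolicity yields
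$$(z|z')_x\leq a+\delta.\tag{5.1}$$

If $|xx'|\leq D$, then $x$ and $x'$ are at uniformly bounded distance in $Q$. This leaves finitely many orbits of pairs of edges, independently of $n$. It is thus enough to fix a pair with $|xx'|\leq D$ for almost every $n$, and to rule out that $(z|z')_x$ has infinite $\omega$-limit. Suppose that it does.

Assume first that $(x',z')=g(x,z)$, where $g$ is a nontrivial element of the stabilizer $L_Q$. For each $i$, the distance from $x$ to $g^ix$ has finite limit, so $(g^iz|g^{i+1}z)_x$ has infinite limit. By hyperbolicity, $(z|g^iz)_x$ has infinite limit for all $i\geq1$. But $L_Q$ is displacing and torsion-free, so $|x\,g^ix|>D$ for large $i$. This contradicts (5.1).

Assume now that the two oriented edges lie in different orbits, and lift them to edges leaving the same cluster of $T$. Choose geodesics between the endpoints of edges equivariantly, and let $s=3D+4\delta+1$. Let $q\in[x,z]$ be at distance $s$ from $x$, and let $q'\in[x',z']$ be at distance $s$ from $x'$. For almost every $n$ we have
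$$(q|z)_x=s,\qquad (z|z')_x\geq s,\qquad (z'|q')_x\geq s-D.$$
Hence $(q|q')_x\geq s-D-2\delta$, and so $d(q,q')\leq 3D+4\delta$.

Attach at $x$ a hair whose tip is sent to $q$, and slide both edges to this tip. The hair adds $s$ to the length. Moving the two ends to $q$ and $q'$ removes $2s$, and moving one of them from $q'$ to $q$ adds at most $3D+4\delta$. This count remains valid if the two ends belong to the same edge of $T/F$, because that edge is longer than $2s$. The length has decreased, which contradicts tautness. ∎

*Proof of Proposition 5.2.* Set $c=4b+6\delta$. For almost every $n$, all long edges have length at least $c+1$. Say that a vertex $w$ is *behind* an oriented long edge $(x,z)$ if it lies on the side of $x$. We claim that
$$(w|z)_x\leq b+\delta\quad\text{whenever $w$ is behind $(x,z)$.}\tag{5.2}$$

We use induction on the number of long edges separating $w$ from $x$. If there is none, this is Lemma 5.3(1). Otherwise, let $(x',z')$ be the last one, oriented so that $z'$ is in the cluster of $x$. By induction, $(w|z')_{x'}\leq b+\delta$. By Lemma 5.3(1),
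$$|xx'|\geq(x|z')_{x'}=|x'z'|-(x|x')_{z'}\geq c+1-b.$$
Hyperbolicity then gives $(w|x)_{x'}\leq b+2\delta$. Therefore $(w|x')_x=|xx'|-(w|x)_{x'}>b+\delta$. Lemma 5.3(2), applied to $(x,z)$ and $(z',x')$, gives $(z|x')_x\leq b$. One more use of hyperbolicity proves (5.2).

Now let $w$ be behind $(x,z)$ and let $w'$ be behind $(z,x)$. By (5.2), $(w'|z)_x=|xz|-(w'|x)_z>b+2\delta$, and hence $(w|w')_x\leq b+2\delta$. Together with $(w'|x)_z\leq b+\delta$, this gives
$$|ww'|\geq|wx|+|xz|+|zw'|-c\geq|wx|+1+|zw'|.$$

Let $u$ and $v$ be separated by the successive long edges $(x_1,z_1),\dots,(x_m,z_m)$, and set $z_0=u$ and $x_{m+1}=v$. Iterating the last inequality, we get
$$|uv|\geq m+\sum_{i=0}^m|z_ix_{i+1}|.$$
The clusters are uniformly quasi-isometrically embedded, so $f_n$ is a quasi-isometric embedding of $\overline T$. Thus the action of $\overline F$ on $\mathcal C(S)$ has finite kernel and quasi-isometrically embedded orbits. The kernel is trivial because $\overline F$ is torsion-free. ∎

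### 5.3. End of the proof

*Proof of Theorem 1.6.* Suppose that $(H_n)$ is a sequence of pairwise non-conjugate exceptional subgroups of rank $k$. Choose surjections $\rho_n:F\to H_n$, and carriers of minimal length with valences at least three. After precomposing the $\rho_n$ with automorphisms of $F$ and discarding a negligible set of indices, we may assume that these carriers have the same $F$-tree $T$.

Let $Q$ be a cluster, and let $A$ be a bounded free factor of $L_Q$. By Lemma 3.5, the group $j(A)$ is conjugate into $H_n$ for almost every $n$. By Grushko's theorem, $A$ has rank at most $k$, with equality only if $A=L_Q$ and $F_Q=F$. In that case almost every $H_n$ is conjugate to $j(A)$, which is excluded.

So $A$ has rank less than $k$. Then $j(A)$ is convex cocompact by Definition 1.5(1), and $A$ is displacing by Lemma 3.5. By Theorem 4.1(1), every $L_Q$ is displacing. Proposition 5.2 shows that almost every $H_n$ is convex cocompact and isomorphic to $\overline F$.

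By Definition 1.5(2), $\overline F$ is then freely indecomposable, of rank $k\geq2$. Hence it equals a single $L_Q$. By Theorem 4.1(2), this $L_Q$ is bounded. It is a bounded free factor of rank $k$, and we have just excluded this. ∎

*Proof of Theorem 1.4.* Purely pseudo-Anosov groups of rank at most one are Schottky. A torsion-free group of rank two which is a nontrivial free product is free. So a two-generator purely pseudo-Anosov subgroup is either Schottky or exceptional. ∎

*Proof of Corollary 1.7.* Let $\mathcal E_k$ represent the conjugacy classes of exceptional subgroups of rank at most $k$. It is finite by Theorem 1.6, and none of its members is Schottky. Finitely generated subgroups of a free group are free and undistorted, so a Schottky group contains no conjugate of a member of $\mathcal E_k$.

Conversely, suppose that $H$ is not Schottky, and let $H'<H$ be a non-Schottky subgroup of minimal rank. Its subgroups of smaller rank are Schottky. If $H'$ is convex cocompact, then it is not free, so it is freely indecomposable by Grushko's theorem. Hence $H'$ is exceptional, which proves (1).

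Pick a nontrivial element in each member of $\mathcal E_k$. For (2), let $\Lambda$ bound their dilatations. For (3), let $\Gamma_k$ be a normal finite index subgroup containing none of them. It exists because $\mathrm{Mod}(S)$ is residually finite (see [Iva92]).

For the last assertion, recall that the word problem and the Nielsen–Thurston type [BH95] are decidable, and that distances in $\mathcal C(S)$ are computable [Sha12]. Given $k$ mapping classes generating a group $H$, run two searches in parallel.

- The first looks for a generating tuple of $H$ whose reduced words satisfy the local condition used in Proposition 3.3. It stops if and only if $H$ is Schottky.
- The second looks in $H$ for a nontrivial element which is not pseudo-Anosov, or for a conjugate of a fixed generating tuple of a member of $\mathcal E_k$. By (1), it stops if and only if $H$ is not Schottky. ∎

## 6. The $Q$-conditions

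*Proof of Theorem 1.10.* Suppose that $(w_n)$ is a sequence of pairwise non-conjugate primitive elements such that each $\rho(w_n)$ moves some curve by at most $\lambda$. Then $\rho(F_2)$ is not convex cocompact, since otherwise these displacements would grow linearly with cyclically reduced length.

Consider the carriers for $\rho$ which have an edge $(v,w_nv)$ of length at most $\lambda$, and choose one of minimal length among them. This edge projects to a loop, so we can again arrange that all valences are at least three. As before, we find automorphisms $\psi_n$ such that the maps $\rho_n=\rho\circ\psi_n$ have carriers on a single tree $T$. We may also assume that $\psi_n(w)$ is conjugate to $w_n^{\pm1}$ for a fixed element $w$. The distinguished edge is short, so the moves of Section 5.1 preserve it. Hence the sequence is taut.

If all bounded free factors of the groups $L_Q$ were cyclic, they would be displacing by Lemma 3.5. Theorem 4.1 and Proposition 5.2 would then make $\rho(F_2)$ convex cocompact. So one of these factors has rank two. By Lemma 3.5, infinitely many of the $\rho\circ\psi_n$ are conjugate to one another. The stabilizer of the conjugacy class of $\rho$ in $\mathrm{Out}(F_2)\simeq\mathrm{GL}_2(\mathbb Z)$ is therefore infinite, and contains an element of infinite order.

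By Nielsen's theorem, the square of this element has a representative $\psi$ fixing the commutator $u$ of a basis. Let $t\in\mathrm{Mod}(S)$ conjugate $\rho$ to $\rho\circ\psi$. It commutes with the pseudo-Anosov element $\rho(u)$, whose centralizer is virtually cyclic [Iva92]. So a positive power of $t$ is a power of $\rho(u)$. Since $\rho$ is injective, a positive power of $\psi$ is inner, which is a contradiction. ∎

**Remark 6.1.** Any two boundary points of $\mathcal C(S)$ are joined by a geodesic [Min10]. Hence Schlich's theorem [Sch25, Cor. 1.3] applies, and the representations of Theorem 1.10 are primitive stable.

## 7. Further questions

The proof gives no bound on the size of exceptional subgroups. An effective version would make the algorithm of Corollary 1.7 explicit, and would reduce Question 1.2 to a finite list of known groups for each surface and rank.

Our use of $\mathrm{Mod}(S)$ in Theorem 1.6 is confined to Section 2. It seems likely that the argument extends to colorable hierarchically hyperbolic groups, but we have not checked this.

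One may also ask whether $\mathrm{Mod}(S)$ has a finite index subgroup in which any two elements commute or generate a free group, as Leininger and Margalit [LM10] proved for pure braid groups. Corollary 1.7 covers the pairs generating purely pseudo-Anosov groups. In general, the walls of Section 4 would have nontrivial stabilizers, and a new argument is needed.
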